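\documentclass[leqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}
\title{Coincidence of Injective and Projective Tensor Products: \\
Subspaces of the Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the subspaces of the Banach spaces that occur in counterexamples to Grothendieck's conjecture on tensor products.
Two Banach spaces $E$ and $F$ embed into infinite-dimensional spaces $X$ and $Y$ with
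$X \hat{\otimes} Y = X \check{\otimes} Y$
if and only if all operators from $c_0$ into $E$ and into $F$ are 2-summing and the injective and Hilbertian norms are equivalent on $E \otimes F$.
As an application, we obtain a counterexample to the conjecture in which $X$ does not have cotype~2.
\end{abstract}

\tableofcontents

\section{Introduction}

The injective and projective norms are the smallest and the largest reasonable crossnorms on the tensor product of two Banach spaces $X$ and $Y$.
Grothendieck~\cite{Gro} conjectured that they can be equivalent only if one of the spaces is finite-dimensional.
Pisier~\cite{Pis83} disproved this by embedding every Banach space of cotype~2 into a space $X$ with
$X \hat{\otimes} X = X \check{\otimes} X$.
Both his space and its dual have cotype~2.
We refer to Pisier~\cite{Pis86} for an account of the subject, to John~\cite{John} and Jarchow and John~\cite{JJ} for locally convex spaces, and to Aubrun et al.~\cite{ALPSW} for estimates in finite dimensions.

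Pisier's theorem leaves open how much geometry the equality
$X \hat{\otimes} Y = X \check{\otimes} Y$ imposes on the factors.
Which spaces can they contain, and must they have cotype~2?
Classical results show that every operator from $c_0$ into a factor is 2-summing.
This property, studied by Dubinsky, Pe{\l}czy\'{n}ski, and Rosenthal~\cite{DPR} and by Maurey~\cite{Mau}, follows from cotype~2.
The reverse implication is recorded as an open question in Casazza and Nielsen~\cite{CN}.
The weaker Orlicz property does not imply cotype~2, by an example of Talagrand~\cite{Tal}.
There is a version of Pisier's embedding for spaces of cotype $q>2$ (see~\cite{Pis99}), but it cannot give the equality of the tensor products in general.
All counterexamples to the conjecture that we know from the literature on Banach spaces have factors of cotype~2.

In this paper, we answer both questions.
Let $\gamma_2$ be the tensor norm of factorization through a Hilbert space.
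Our main result (Theorem~\ref{main}) says that Banach spaces $E$ and $F$ are contained in infinite-dimensional spaces $X$ and $Y$ with
$X \hat{\otimes} Y = X \check{\otimes} Y$
exactly when the following two conditions hold:
\begin{enumerate}
\item every operator from $c_0$ into $E$ or into $F$ is 2-summing;
\item the norm $\gamma_2$ is equivalent to the injective norm on $E \otimes F$.
\end{enumerate}
If $E=F$, one can take $X=Y$.
Spaces of cotype~2 satisfy both conditions, so this includes the embedding theorem quoted above.
We then construct a space $E$ that satisfies the first condition, while the second fails on $E \otimes E$.
It yields a counterexample $(X,Y)$ to Grothendieck's conjecture in which $X$ does not have cotype~2.
This $X$ does not even embed into a space $X_1$ with $X_1 \hat{\otimes} X_1 = X_1 \check{\otimes} X_1$.

Several ideas in the proof come from earlier work.
Enlarging a space so that prescribed operators extend is the method of Kislyakov~\cite{Kis} and Pisier~\cite{Pis83}.
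Gluing along operators of small norm appears in~\cite{Pis83} and in Bourgain and Pisier~\cite{BP}.
The use of the Hardy space $H^1$ for this problem is also due to Pisier~\cite{Pis83}, and it rests on the work of Bourgain~\cite{Bou}.
In Pisier's construction, cotype~2 is kept under control through a sequence of enlargements, and his factorization theorem~\cite{Pis80} then applies to the limit.
Neither step is available under our hypotheses.
We instead perform all the gluings at once, by perturbing a single subspace of $E \oplus_1 L^1(\mu)$, and show that a lifting property of the quotient survives the perturbation.

The sections are arranged as follows.
Section~2 fixes the notation and recalls the facts on 2-summing operators that we need.
In Section~3, we lift operators through quotients of $L^1$ by $H^1$ and by a lacunary extension of $H^1$ (Proposition~\ref{lift}).
Section~4 contains the construction and the proof of the main theorem.
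The factor without cotype~2 is obtained in Section~5 (Corollary~\ref{nocotype}).
Appendix~A supplies the Gaussian estimates used there.

\section{Settings}

All Banach spaces and tensor products are real, and operators are bounded and linear.
Spaces of complex-valued functions are regarded as real Banach spaces.
The letter $C$ denotes an absolute constant that may change from line to line.
We write $\abs{\,\cdot\,}$ for Euclidean norms and $(e_k)$ for unit vector bases.

For $t \in E \otimes F$, let $\norm{t}_\vee$ and $\norm{t}_\wedge$ be the injective and projective norms, and let
\begin{equation*}
\gamma_2(t) = \inf \Bigl\{ \norm{A}\norm{B} \Bigm| t = \sum_{k=1}^n Ae_k \otimes Be_k, \ A \colon \ell_2^n \to E, \ B \colon \ell_2^n \to F, \ n \geq 1 \Bigr\}.
\end{equation*}
This is a norm, and $\norm{t}_\vee \leq \gamma_2(t) \leq \norm{t}_\wedge$.
Neither $\norm{t}_\vee$ nor $\gamma_2(t)$ changes when $E$ and $F$ are replaced by larger spaces.
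If $G$ is finite-dimensional, we identify $G \otimes F$ with the space of operators from $G^*$ to $F$.
Then $\norm{t}_\vee$ is the operator norm and $\gamma_2(t)$ is the norm of factorization through a Hilbert space.
See Defant and Floret~\cite{DF} for these facts.

\begin{Def}
We call $(X,Y)$ a \emph{coincidence pair} if $X$ and $Y$ are infinite-dimensional Banach spaces and the injective and projective norms are equivalent on $X \otimes Y$.
\end{Def}

Let $\pi_2$ denote the 2-summing norm.
By Pietsch's theorem, an operator $u \colon \ell_\infty^m \to E$ satisfies $\pi_2(u) \leq c$ if and only if there is a probability vector $p$ such that
\begin{equation*}
\norm{ua} \leq c \Bigl( \sum_{i=1}^m p_i a_i^2 \Bigr)^{1/2}, \qquad a \in \ell_\infty^m.
\end{equation*}
Define
\begin{equation*}
K(E) = \sup \{ \pi_2(u) \mid u \colon \ell_\infty^m \to E, \ \norm{u} \leq 1, \ m \geq 1 \}.
\end{equation*}
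This is finite if and only if every operator from $c_0$ into $E$ is 2-summing.
We have $K(G) \leq K(E)$ for $G \subset E$, and $K(E \oplus_1 F) \leq K(E) + K(F)$.
Moreover, $K(E)$ is finite when $E$ has cotype~2, in particular for Hilbert spaces, $L^1$-spaces, and $\ell_2(\ell_1)$.
See Diestel, Jarchow, and Tonge~\cite[Chapters 2 and 11]{DJT}.

\begin{Def}
A pair of Banach spaces $(E,F)$ satisfies \emph{Condition~(H)} if the following hold:
\begin{enumerate}
\item[(H1)] $K(E)$ and $K(F)$ are finite;
\item[(H2)] the norms $\gamma_2$ and $\norm{\,\cdot\,}_\vee$ are equivalent on $E \otimes F$.
\end{enumerate}
\end{Def}

The basic examples are given by the following factorization theorem.

\begin{Th}[Pisier~\cite{Pis80}, {\cite[Theorem 4.1]{Pis86}}] \label{pisier}
If $E$ and $F$ have cotype~2, then $(E,F)$ satisfies (H2).
\end{Th}

We shall use (H1) through the following standard change of density.
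Here $0/0=0$.

\begin{Lem} \label{density}
Let $G$ be finite-dimensional and let $v \colon G^* \to L^1(\mu;\mathbb{C})$ be an operator.
Then there is a function $\Delta \geq 0$ with $\int \Delta \,\mathrm{d}\mu \leq 1$ such that
\begin{equation*}
\Bigl( \int \frac{\abs{vx}^2}{\Delta} \,\mathrm{d}\mu \Bigr)^{1/2} \leq 2K(G) \norm{v} \norm{x}, \qquad x \in G^*.
\end{equation*}
In particular, $\gamma_2(v) \leq 2K(G)\norm{v}$.
\end{Lem}

\begin{proof}
Suppose first that $v$ takes values in the real-valued functions.
The inequality $\pi_2(v^*) \leq K(G)\norm{v}$ gives, by duality,
\begin{equation*}
\int \Bigl( \sum_k \abs{vx_k}^2 \Bigr)^{1/2} \mathrm{d}\mu
\leq K(G)\norm{v} \Bigl( \sum_k \norm{x_k}^2 \Bigr)^{1/2}
\end{equation*}
for all finite families $(x_k)$.
By Maurey's factorization theorem~\cite{Mau}, this is equivalent to the existence of $\Delta$, with the constant $K(G)\norm{v}$.
In general, take the average of the densities for the real and imaginary parts of $v$.
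The last assertion holds because the inclusion of $L^2(\Delta^{-1}\mu)$ into $L^1(\mu)$ is contractive.
\end{proof}

\begin{Lem} \label{sums}
If $(E,F)$ satisfies (H), then so does $(E \oplus_1 L, F \oplus_1 L')$ for any real or complex $L^1$-spaces $L$ and $L'$.
\end{Lem}

\begin{proof}
Condition (H1) is clear.
For (H2), split a tensor into its four components.
The component in $E \otimes F$ is covered by the assumption, and the other three by Lemma~\ref{density}.
\end{proof}

\section{Liftings modulo Hardy spaces}

In this section, $L^p$ is the complex Lebesgue space of the unit circle $\mathbb{T}$ with its normalized measure, and $H^1 \subset L^1$ is the Hardy space.
Let $R$ be the closed complex span of $(z^{-2^k})_{k \geq 1}$ in $L^2$.
All the $L^p$-norms with $0<p<\infty$ are equivalent on $R$, and the Riesz projection maps $L^1$ boundedly into $L^{1/2}$ (see Zygmund~\cite{Zyg}).
Hence
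\begin{equation} \label{lacunary}
\norm{r}_4 \leq C \dist(r,H^1), \qquad r \in R,
\end{equation}
where distances are taken in $L^1$.
We consider the subspaces
\begin{equation*}
S_1 = H^1, \qquad S_2 = H^1 + R
\end{equation*}
of $L^1$ and the maps $\rho_\sigma \colon S_\sigma \to \ell_2$ given by
\begin{equation*}
\rho_1 f = \bigl( \operatorname{Re} \hat{f}(2^k) \bigr)_{k \geq 1}, \qquad
\rho_2 f = \bigl( \operatorname{Re} \hat{f}(-2^k) \bigr)_{k \geq 1}.
\end{equation*}
By \eqref{lacunary}, $S_2$ is closed and $\rho_2$ is bounded.
The boundedness of $\rho_1$ is Paley's inequality.
Fix a constant $C_1$ that bounds the norms of both maps.

Given a Banach space $E$ and a family $(\sigma_i)_{i \in I}$ in $\{1,2\}$, set
\begin{equation} \label{ZN}
L = \Bigl( \bigoplus_{i \in I} L^1 \Bigr)_{\ell_1}, \qquad
Z = E \oplus_1 L, \qquad
N_0 = \Bigl( \bigoplus_{i \in I} S_{\sigma_i} \Bigr)_{\ell_1} \subset L.
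\end{equation}
Note that $L$ is itself a complex $L^1$-space.

\begin{Prop} \label{lift}
There is an absolute constant $C_2 \geq 1$ with the following property.
Let $\kappa \geq 1$ and put $\lambda(\kappa) = C_2 \kappa^5$.
If $G$ is finite-dimensional and $K(G) \leq \kappa$, then every operator $u \colon G^* \to Z/N_0$ has a linear lifting $G^* \to Z$ of norm at most $\lambda(\kappa)\norm{u}$.
\end{Prop}

The proof follows the interpolation argument of Bourgain~\cite{Bou}.
We treat the Hilbertian summand of $S_2$ in the spirit of Kislyakov~\cite{Kis} and Pisier~\cite{Pis78}.
We need the following theorem on weighted projections.

\begin{Th}[Bourgain~{\cite[Section 1]{Bou}}] \label{bourgain}
For every probability density $\Delta$ on $\mathbb{T}$, there are a probability density $w \geq \Delta/C$ and a complex-linear projection $P$ of $L^2(w)$ onto the closure $H^2(w)$ of the analytic polynomials such that $P$ has norm at most $C$ on $L^2(w)$, on $L^4(w)$, and from $L^1(w)$ to weak $L^1(w)$.
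\end{Th}

For an integrable function $\Delta \geq 0$, define
\begin{equation*}
\norm{f}_\Delta = \Bigl( \int \Delta \Bigr)^{1/2} \Bigl( \int \frac{\abs{f}^2}{\Delta} \Bigr)^{1/2}
\end{equation*}
on the space $D_\Delta$ of functions for which the second integral is finite.
Then $\norm{f}_1 \leq \norm{f}_\Delta$.

\begin{Lem} \label{correction}
Let $\sigma \in \{1,2\}$ and let $\Delta \geq 0$ be integrable.
There is a linear map $Q \colon D_\Delta \to L^1$ such that
\begin{equation*}
Qf - f \in S_\sigma, \qquad
\norm{Qf}_1 \leq C \dist(f,S_\sigma)^{1/6} \norm{f}_\Delta^{5/6}
\end{equation*}
for all $f \in D_\Delta$.
\end{Lem}

\begin{proof}
We may assume that $\int \Delta = 1$.
Take $w$ and $P$ from Theorem~\ref{bourgain} for the density $(1+\Delta)/2$, and write $\norm{\,\cdot\,}_{p,w}$ for the norm of $L^p(w)$.
By the weak type estimate, $P$ extends to a bounded map from $L^1(w)$ to $L^{1/2}(w)$.
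Let $\Phi \in H^1$ be an outer function with $\abs{\Phi} = w$, and define
\begin{equation*}
Tf = f/\Phi - P(f/\Phi), \qquad f \in L^1.
\end{equation*}
Then $\norm{Tf}_{1/2,w} \leq C \norm{f}_1$.
The products of $\Phi$ with analytic polynomials are dense in $H^1$, so $T$ vanishes on $H^1$.
Since $\Phi H^2(w) \subset H^1$, we also have
\begin{equation} \label{coset}
\Phi Tf - f \in H^1 \quad \text{whenever } f/\Phi \in L^2(w).
\end{equation}
This applies to $f \in D_\Delta$, for which $\norm{Tf}_{2,w} \leq C \norm{f}_\Delta$.
We shall also use H\"{o}lder's inequality in the form
\begin{equation} \label{holder}
\norm{h}_{1,w} \leq \norm{h}_{4/3,w} \leq \norm{h}_{1/2,w}^{1/6} \norm{h}_{2,w}^{5/6}.
\end{equation}

\emph{Case 1: $\sigma=1$.}
Put $Qf = \Phi Tf$.
We have $\norm{Qf}_1 = \norm{Tf}_{1,w}$ and $\norm{Tf}_{1/2,w} \leq C\dist(f,H^1)$.
The assertion follows from \eqref{coset} and \eqref{holder}.

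\emph{Case 2: $\sigma=2$.}
Let $r \in R$.
As $w$ is bounded below by an absolute constant, \eqref{lacunary} and \eqref{coset} give
\begin{equation} \label{TR}
\norm{Tr}_{4,w} \leq C\norm{r}_4 \leq C \dist(r,H^1) \leq C \norm{Tr}_{1,w}.
\end{equation}
Thus $T(R)$ is closed in $L^2(w)$.
Let $\Pi$ be the orthogonal projection onto it.
From $\norm{\Pi h}_{2,w}^2 \leq \norm{h}_{4/3,w} \norm{\Pi h}_{4,w}$ and \eqref{TR}, we obtain
\begin{equation} \label{Pi}
\norm{\Pi h}_{2,w} \leq C \norm{h}_{4/3,w}, \qquad h \in L^2(w).
\end{equation}
Put $Qf = \Phi(Tf - \Pi Tf)$.
Since $\Phi T(R) \subset S_2$ by \eqref{coset}, we have $Qf - f \in S_2$.

Consider any decomposition $f = f_0 + s + r$ with $s \in H^1$, $r \in R$, and $\norm{f_0}_1 \leq \norm{f}_1$.
Then $\dist(r,H^1) \leq 2\norm{f}_\Delta$.
By \eqref{TR}, the function $h = Tf - Tr = Tf_0$ satisfies
\begin{equation*}
\norm{h}_{2,w} \leq C\norm{f}_\Delta, \qquad \norm{h}_{1/2,w} \leq C\norm{f_0}_1.
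\end{equation*}
Moreover, $Qf = \Phi(h - \Pi h)$.
Hence \eqref{holder} and \eqref{Pi} yield
$\norm{Qf}_1 \leq C \norm{f_0}_1^{1/6}\norm{f}_\Delta^{5/6}$.
Taking the infimum over the decompositions finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lift}]
Since $Z/N_0 = E \oplus_1 L/N_0$, it suffices to treat an operator $u \colon G^* \to L/N_0$ of norm one.
Let $M$ be the infimum of the norms of its linear liftings, so that $1 \leq M<\infty$.
Choose a lifting $v$ with $\norm{v} \leq 2M$.
Let $\Delta = (\Delta_i)_{i \in I}$ be given for $v$ by Lemma~\ref{density}, and let $Q_i$ be given for $\sigma_i$ and $\Delta_i$ by Lemma~\ref{correction}.

Take $x \in G^*$ with $\norm{x} \leq 1$ and write $vx = (f_i)$.
The Cauchy--Schwarz inequality gives $\sum_i \norm{f_i}_{\Delta_i} \leq 4\kappa M$, and we have
$\sum_i \dist(f_i,S_{\sigma_i}) = \norm{ux} \leq 1$.
Therefore, by H\"{o}lder's inequality,
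\begin{equation*}
\sum_i \norm{Q_i f_i}_1 \leq C (4\kappa M)^{5/6}.
\end{equation*}
The map $x \mapsto (Q_i f_i)$ is again a linear lifting of $u$.
It follows that $M \leq C(4\kappa M)^{5/6}$, and so $M \leq C\kappa^5$.
\end{proof}

\section{Embeddings into coincidence pairs}

\subsection{Preliminaries}

We associate a space $E_\eta$ with each Banach space $E$ and each $\eta \in (0,1/16]$.
Choose a set $I$ whose cardinality is the larger of $\aleph_0$ and the density character of $E$, and let $Z = Z_E$ be as in \eqref{ZN}.
The density character of $Z$ is at most the cardinality of $I$.
We can therefore choose numbers $\sigma_i \in \{1,2\}$ and $n_i \geq 1$ and contractions $A_i \colon \ell_2^{n_i} \to Z$, indexed by $i \in I$, with the following property.
For every $\sigma$ and $n$, the operators $A_i$ with $(\sigma_i,n_i) = (\sigma,n)$ are norm dense among the contractions from $\ell_2^n$ to $Z$.
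We extend $A_i$ to $\ell_2$ by setting $A_i e_k = 0$ for $k > n_i$.

Let $N_0$ be the subspace in \eqref{ZN} determined by $(\sigma_i)$.
Define $V \colon N_0 \to Z$ by
\begin{equation*}
V\bigl( (s_i)_{i \in I} \bigr) = \frac{\eta}{C_1} \sum_{i \in I} A_i \rho_{\sigma_i} s_i.
\end{equation*}
Then $\norm{V} \leq \eta$, so that $N = \{ s - Vs \mid s \in N_0 \}$ is a closed subspace of $Z$.
We set
\begin{equation*}
E_\eta = Z/N
\end{equation*}
and denote the quotient map by $q = q_E$.
The space $Z$ does not depend on $\eta$, and $E_\eta$ is separable if $E$ is.

\begin{Lem} \label{perturb}
The space $E_\eta$ has the following properties.
\begin{enumerate}
\item[(i)] The restriction of $q$ to $E$ is an isometry.
\item[(ii)] Suppose that $\kappa \geq 1$ and $16\eta\lambda(\kappa) \leq 1$.
If $G$ is finite-dimensional and $K(G) \leq \kappa$, then every operator $u \colon G^* \to E_\eta$ has a linear lifting $G^* \to Z$ of norm at most $7\lambda(\kappa)\norm{u}$.
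\end{enumerate}
\end{Lem}

\begin{proof}
(i)
For $e \in E$ and $s \in N_0$, we have
$\norm{e + s - Vs} \geq \norm{e} + \norm{s} - \eta\norm{s} \geq \norm{e}$.

(ii)
Write $\lambda = \lambda(\kappa)$ and assume that $\norm{u} = 1$.
Let $v$ be any linear lifting of $u$, and put $M = \norm{v} \geq 1$.
For $\norm{x} \leq 1$, we can write
\begin{equation*}
vx = y + s - Vs, \qquad \norm{y} \leq 2, \quad s \in N_0.
\end{equation*}
Here $\norm{s} \leq (M+2)/(1-\eta) \leq 4M$, and so $\dist(vx,N_0) \leq 2 + 4\eta M$.
Apply Proposition~\ref{lift} to the composition of $v$ with the quotient map onto $Z/N_0$.
It provides a linear map $h \colon G^* \to N_0$ such that
\begin{equation*}
\norm{v - h} \leq \lambda(2 + 4\eta M) \leq 2\lambda + M/4.
\end{equation*}
Since $h - Vh$ takes values in $N$, the operator $v' = v - h + Vh$ is another lifting of $u$.
Its norm satisfies
\begin{equation*}
\norm{v'} \leq 2\lambda + M/4 + \eta(2\lambda + 5M/4) \leq 3\lambda + M/2.
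\end{equation*}
Consequently, the infimum of the norms of the liftings is at most $6\lambda$.
\end{proof}

The relations imposed by $N$ make Hilbertian tensors small in the projective norm.

\begin{Lem} \label{fejer}
Let $E$ and $F$ be Banach spaces.
For every $t \in Z_E \otimes Z_F$,
\begin{equation*}
\norm{(q_E \otimes q_F)t}_{\wedge} \leq 2(C_1/\eta)^2 \gamma_2(t),
\end{equation*}
where the projective norm is that of $E_\eta \otimes F_\eta$.
\end{Lem}

\begin{proof}
It suffices to obtain the bound $2(C_1/\eta)^2$ when
$t = \sum_{k=1}^n Ae_k \otimes Be_k$ and $A$, $B$ are contractions.
By density, we may assume that $A$ is one of the operators in the definition of $E_\eta$ with $\sigma = 2$, and that $B$ is one of those for $F_\eta$ with $\sigma=1$.
Restrict $q_E$ and $q_F$ to the corresponding copies of $L^1$ and multiply them by $C_1/\eta$.
We get real-linear operators $\alpha \colon L^1 \to E_\eta$ and $\beta \colon L^1 \to F_\eta$ of norm at most $C_1/\eta$ such that
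\begin{equation} \label{extension}
\alpha = q_E A \rho_2 \ \text{ on } S_2, \qquad \beta = q_F B \rho_1 \ \text{ on } S_1.
\end{equation}

Let $\mathcal{F}_m(z) = \sum_l c_l z^l$ be the Fej\'{e}r kernel, where $c_l = (1 - \abs{l}/m)_+$.
For $\omega,\zeta \in \mathbb{T}$, the function $f_{\omega,\zeta}(z) = \omega \mathcal{F}_m(\zeta z)$ has norm one in $L^1$.
Hence the tensor
\begin{equation*}
t_m = 2 \int_{\mathbb{T}^2} \alpha\bigl( \overline{f_{\omega,\zeta}} \bigr) \otimes \beta(f_{\omega,\zeta}) \,\mathrm{d}\omega \,\mathrm{d}\zeta
\end{equation*}
satisfies $\norm{t_m}_\wedge \leq 2(C_1/\eta)^2$.
The real and imaginary parts of the functions $\omega\zeta^l$, $l \in \mathbb{Z}$, form an orthogonal system on $\mathbb{T}^2$, and each has squared norm $1/2$.
Thus
\begin{equation*}
t_m = \sum_l c_l^2 \bigl\{ \alpha(z^{-l}) \otimes \beta(z^l) - \alpha(\mathrm{i}z^{-l}) \otimes \beta(\mathrm{i}z^l) \bigr\}.
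\end{equation*}
By \eqref{extension}, $\alpha$ vanishes on $H^1$, which removes the terms with $l \leq 0$.
For $l>0$, we have $\beta(\mathrm{i}z^l) = 0$, and $\beta(z^l) = 0$ unless $l = 2^k$ with $1 \leq k \leq n$.
Therefore
\begin{equation*}
t_m = \sum_{k=1}^n c_{2^k}^2 \, q_E Ae_k \otimes q_F Be_k.
\end{equation*}
Letting $m \to \infty$ proves the lemma.
\end{proof}

\subsection{The embedding theorem}

\begin{Th} \label{main}
For Banach spaces $E$ and $F$, the following assertions are equivalent:
\begin{enumerate}
\item[(i)] there is a coincidence pair $(X,Y)$ such that $E$ embeds isomorphically into $X$ and $F$ into $Y$;
\item[(ii)] the pair $(E,F)$ satisfies Condition~(H).
\end{enumerate}
When they hold, the embeddings can be chosen isometric.
Moreover, one can take $X$ and $Y$ separable if $E$ and $F$ are separable, and $X=Y$ if $E=F$.
\end{Th}

The implication from (i) to (ii) is a combination of classical theorems.
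We include it as the first step of the proof.

\begin{proof}
\emph{Step 1: Necessity of (H).}
Condition~(H) passes to subspaces and to isomorphic copies, so we only need to verify it for a coincidence pair $(X,Y)$.
Condition (H2) follows from $\gamma_2 \leq \norm{\,\cdot\,}_\wedge$.

By the theorems of Pisier~\cite{Pis82} and of Figiel and Tomczak-Jaegermann~\cite{FT}, an infinite-dimensional space that does not contain the spaces $\ell_1^m$ uniformly contains uniformly complemented copies of the spaces $\ell_2^n$.
If this happened for $Y$, the injective and projective norms on $X \otimes \ell_2^n$ would be equivalent uniformly in $n$.
But Dvoretzky's theorem gives $A \colon \ell_2^n \to X$ with $\abs{h} \leq \norm{Ah} \leq 2\abs{h}$, and the tensor $t = \sum_k Ae_k \otimes e_k$ satisfies
\begin{equation*}
\norm{t}_\vee \leq 2, \qquad \norm{t}_\wedge \geq \pi_2(A) \geq \sqrt{n}.
\end{equation*}
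Thus $Y$ contains the spaces $\ell_1^m$ uniformly.
By (H2), there is a constant $c$ such that $\gamma_2(u) \leq c\norm{u}$ for all $m$ and all $u \colon \ell_\infty^m \to X$.
Hence $K(X) \leq cK(\ell_2)$.
By symmetry, $K(Y)$ is finite as well.

\emph{Step 2: Choice of $X$ and $Y$.}
Assume (H).
By Lemma~\ref{sums}, we may add a summand $\ell_1$ to $E$ and to $F$, and so suppose that both are infinite-dimensional.
The same lemma shows that $(Z_E,Z_F)$ satisfies (H).
Let $\Gamma$ be such that $\gamma_2 \leq \Gamma \norm{\,\cdot\,}_\vee$ on $Z_E \otimes Z_F$, and put
\begin{equation*}
\kappa_0 = \max\{ K(Z_E), K(Z_F), K(\ell_1) \}, \qquad
\kappa_1 = 7\lambda(\kappa_0)\kappa_0, \qquad
\eta = \frac{1}{16\lambda(\kappa_1)}.
\end{equation*}
Let $X = E_\eta$ and $Y = F_\eta$.
These spaces contain $E$ and $F$ isometrically by Lemma~\ref{perturb}~(i).

Since $\kappa_0 \leq \kappa_1$, Lemma~\ref{perturb}~(ii) applies both with $\kappa_0$ and with $\kappa_1$.
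Taking $\kappa = \kappa_0$ and $G = \ell_1^m$, we see that every contraction $\ell_\infty^m \to X$ lifts to $Z_E$ with norm at most $7\lambda(\kappa_0)$.
It follows that
\begin{equation} \label{KX}
K(X) \leq 7\lambda(\kappa_0) K(Z_E) \leq \kappa_1.
\end{equation}

\emph{Step 3: Lifting a tensor in both variables.}
Let $t \in X \otimes Y$.
Then $t \in G \otimes Y$ for a finite-dimensional $G \subset X$, and $K(G) \leq \kappa_1$ by \eqref{KX}.
Lifting the corresponding operator $G^* \to Y$, we find $t' \in X \otimes Z_F$ with
\begin{equation*}
(\mathrm{id} \otimes q_F)t' = t, \qquad \norm{t'}_\vee \leq 7\lambda(\kappa_1)\norm{t}_\vee.
\end{equation*}
In turn, $t' \in X \otimes G'$ for a finite-dimensional $G' \subset Z_F$, and $K(G') \leq \kappa_0$.
Lifting the corresponding operator $(G')^* \to X$, we find $t'' \in Z_E \otimes Z_F$ with
\begin{equation*}
(q_E \otimes q_F)t'' = t, \qquad \norm{t''}_\vee \leq 49\lambda(\kappa_0)\lambda(\kappa_1)\norm{t}_\vee.
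\end{equation*}
Lemma~\ref{fejer} now gives
\begin{equation*}
\norm{t}_\wedge \leq 2(C_1/\eta)^2 \gamma_2(t'') \leq 98 (C_1/\eta)^2 \Gamma \lambda(\kappa_0)\lambda(\kappa_1) \norm{t}_\vee.
\end{equation*}
Thus $(X,Y)$ is a coincidence pair.
The remaining assertions are clear from the construction.
\end{proof}

Taking $F = \{0\}$ and $F=E$, respectively, we obtain the following consequences.

\begin{Cor} \label{single}
Let $E$ be a Banach space.
\begin{enumerate}
\item[(i)] $E$ embeds into a member of some coincidence pair if and only if every operator from $c_0$ into $E$ is 2-summing.
\item[(ii)] $E$ embeds into an infinite-dimensional space $X$ with $X \hat{\otimes} X = X \check{\otimes} X$ if and only if $(E,E)$ satisfies (H).
\end{enumerate}
\end{Cor}

\section{A factor without cotype 2}

In this section, we show that the two classes in Corollary~\ref{single} are different.

\begin{Th} \label{example}
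There is a separable Banach space $E$ such that $K(E)$ is finite and $(E,E)$ does not satisfy (H2).
\end{Th}

We first describe the data from which $E$ is built.
Divide the positive integers into consecutive intervals $B_1,B_2,\dots$, where $B_J$ has $J$ elements, and put $\delta_j = 2^{-j}$.
For each $J$, we shall choose an integer $b_J \geq 2$.
If $j$ is the $r$th element of $B_J$, set
\begin{equation*}
k_j = b_J^{10^r}, \qquad d_j = k_j^3, \qquad H_j = \ell_2^{d_j}.
\end{equation*}
Let $\Omega_1,\Omega_2,\dots$ be disjoint sets, where $\Omega_J$ has $N_J = b_J^{10^{J+1}}$ elements.
We shall also choose vectors $\xi_{\omega,j} \in H_j$ for $\omega \in \Omega_J$ and $j \in B_J$.
For $\Sigma \subset \Omega_J$, let $\Xi_{j,\Sigma} \colon \ell_2(\Sigma) \to H_j$ be the operator that sends $e_\omega$ to $\xi_{\omega,j}$.
For an operator $A$ from $H_j$ into a Hilbert space, let
$\tau(A) = d_j^{-1/2}\norm{A}_{\HS}$ be its normalized Hilbert--Schmidt norm.
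Finally, for a finitely supported sequence $x = (x_j)$ with $x_j \in H_j$ and for $\omega \in \Omega_J$, define
\begin{equation*}
\abs{x} = \Bigl( \sum_j \abs{x_j}^2 \Bigr)^{1/2}, \qquad
\abs{x}_J = \Bigl( \sum_{j \in B_J} \frac{\abs{x_j}^2}{d_j} \Bigr)^{1/2}, \qquad
\varphi_\omega(x) = \sum_{j \in B_J} \langle \xi_{\omega,j}, x_j \rangle.
\end{equation*}

\begin{Lem} \label{frames}
The integers $b_J$ and the vectors $\xi_{\omega,j}$ can be chosen so that the following hold for all $J$ and $j \in B_J$.
\begin{enumerate}
\item[(a)] $\sum_{i<j} d_i \leq \delta_j^2 d_j$ and $\sum_{i \in B_J,\, i<j} 2k_i^7 \leq k_j$.
\item[(b)] $\norm{\Xi_{j,\Sigma}} \leq 2$ for every $\Sigma \subset \Omega_J$ with $\#\Sigma \leq k_j$.
\item[(c)] For every operator $A$ from $H_j$ into a Hilbert space, there is a set $W \subset \Omega_J$ with $\# W \leq k_j^7$ such that
\begin{equation*}
\norm{A\Xi_{j,\Sigma}} \leq \tau(A) + 5\delta_j\norm{A}
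\end{equation*}
for every $\Sigma \subset \Omega_J \setminus W$ with $\#\Sigma \leq k_j$.
\item[(d)] There is an orthogonal map $U_j$ of $H_j$ such that
$\abs{\langle U_j\xi_{\omega,j},\xi_{\omega',j} \rangle} \leq \delta_j/k_j$ for all $\omega,\omega' \in \Omega_J$.
\item[(e)] $\abs{x}_J \leq 2N_J^{-1} \sum_{\omega \in \Omega_J} \abs{\varphi_\omega(x)}$ for all $x$.
\end{enumerate}
\end{Lem}

The lemma is proved in Appendix~A.
We call a sequence $\Sigma = (\Sigma_j)$ \emph{admissible} if $\Sigma_j \subset \Omega_J$ and $\#\Sigma_j \leq k_j$ whenever $j \in B_J$.
Define
\begin{equation*}
\nu_\Sigma(x) = \biggl( \sum_{\omega} \Bigl( \sum_{j \colon \omega \in \Sigma_j} \abs{\langle \xi_{\omega,j},x_j \rangle} \Bigr)^2 \biggr)^{1/2}, \qquad
\norm{x} = \max \Bigl\{ \abs{x}, \ \sup_{\Sigma \text{ admissible}} \nu_\Sigma(x) \Bigr\}.
\end{equation*}
By (b), this norm is finite on finitely supported sequences.
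Let $E$ be the completion.

Each seminorm $\nu_\Sigma$ is induced by a linear map into $\ell_2(\ell_1)$.
The point of the proof below is that, on the range of a given operator from $\ell_\infty^m$, one of these seminorms dominates all the others up to a Hilbertian error.

\begin{proof}[Proof of Theorem~\ref{example}]
In Steps~1--3, we fix a contraction $u \colon \ell_\infty^m \to E$ and prove that $\pi_2(u) \leq C$.
By approximation, we may assume that the vectors $x^i = ue_i$ are finitely supported.

\emph{Step 1: Choice of weights.}
Let $(\theta_J)$ be a finitely supported probability vector.
For any signs and any points $\omega_J \in \Omega_J$, the functional
$\psi = \sum_J \pm\theta_J^{1/2}\varphi_{\omega_J}$ has norm at most one on $E$.
Indeed, $\abs{\psi} \leq \nu_\Sigma$ when $\Sigma_j = \{\omega_J\}$ for $j \in B_J$.
Hence $\sum_i \abs{\psi(x^i)} \leq 1$.
Average this inequality over independent uniform signs and points.
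The inequalities of Khintchine and Minkowski, together with (e), give
\begin{equation*}
\sum_{i=1}^m \Bigl( \sum_J \theta_J \abs{x^i}_J^2 \Bigr)^{1/2} \leq 2\sqrt{2}.
\end{equation*}
Equivalently, $\inf_p \sum_{i,J} \theta_J \abs{x^i}_J^2/p_i \leq 8$, where $p$ ranges over the strictly positive probability vectors.
The sum is convex in $p$ and affine in $\theta$, and only finitely many $J$ contribute.
By the minimax theorem, there is a $p$ with $\sum_i \abs{x^i}_J^2/p_i \leq 9$ for all $J$.

The operator $u$ is also a contraction into the Hilbert norm $\abs{\,\cdot\,}$, and $K(\ell_2)$ is finite.
Replace $p$ by its average with a Pietsch vector for that operator.
Let $\mathcal{H}$ be $\mathbb{R}^m$ with the norm $\norm{a}_{\mathcal{H}} = (\sum_i p_ia_i^2)^{1/2}$, and let $u_j \colon \mathcal{H} \to H_j$ be the $j$th component of $u$.
With $\tau_j = \tau(u_j^*)$, we then have
\begin{equation} \label{weights}
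\abs{ua} \leq C\norm{a}_{\mathcal{H}}, \qquad
\sum_{j \in B_J} \tau_j^2 = \sum_{i=1}^m \frac{\abs{x^i}_J^2}{p_i} \leq 18
\end{equation}
for all $a$ and $J$.

\emph{Step 2: Exceptional sets.}
Let $P_j$ be the orthogonal projection of $\mathcal{H}$ onto the sum of the ranges of $u_1^*,\dots,u_j^*$, with $P_0=0$.
The projections $Q_j = P_j - P_{j-1}$ are mutually orthogonal, and
\begin{equation*}
u_j^* = Q_ju_j^* + P_{j-1}u_j^*.
\end{equation*}
Both terms have norm at most $C$, and $\tau(Q_ju_j^*) \leq \tau_j$.
By (a), the second term has rank at most $\delta_j^2d_j$, so $\tau(P_{j-1}u_j^*) \leq C\delta_j$.
Apply (c) to the two terms and let $W_j$ be the union of the resulting sets.
Then $\#W_j \leq 2k_j^7$, and
\begin{equation} \label{generic}
\abs{\Xi_{j,\Sigma}^* u_ja} \leq \tau_j\norm{Q_ja}_{\mathcal{H}} + C\delta_j\norm{a}_{\mathcal{H}}
\end{equation}
whenever $j \in B_J$, $\Sigma \subset \Omega_J \setminus W_j$, and $\#\Sigma \leq k_j$.
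Put
\begin{equation*}
\Sigma^0_j = \bigcup_{i \in B_J,\, i<j} W_i, \qquad j \in B_J.
\end{equation*}
The sequence $\Sigma^0$ is admissible by (a).

\emph{Step 3: Domination of the seminorms.}
Let $\Sigma$ be admissible and let $x = ua$.
Denote by $j(\omega)$ the least $j$ with $\omega \in W_j$, and put $j(\omega) = \infty$ if there is none.
We divide the pairs $(\omega,j)$ with $\omega \in \Sigma_j$ into three classes and estimate their contributions to $\nu_\Sigma(x)$ separately.

If $j > j(\omega)$, then $\omega \in \Sigma^0_j$.
These pairs contribute at most $\nu_{\Sigma^0}(x)$.

Among the pairs with $j = j(\omega)$, each $\omega$ occurs at most once.
By (b), they contribute at most
\begin{equation*}
\Bigl( \sum_j \abs{\Xi_{j,\Sigma_j}^* x_j}^2 \Bigr)^{1/2} \leq 2\abs{x} \leq C\norm{a}_{\mathcal{H}}.
\end{equation*}

If $j < j(\omega)$, then $\omega \notin W_j$.
By the triangle inequality in $\ell_2(\Omega_J)$, \eqref{generic}, and \eqref{weights}, the pairs of this class with $j \in B_J$ contribute at most
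\begin{equation*}
\sum_{j \in B_J} \abs{\Xi_{j,\Sigma_j \setminus W_j}^* x_j}
\leq \sqrt{18} \Bigl( \sum_{j \in B_J} \norm{Q_ja}_{\mathcal{H}}^2 \Bigr)^{1/2} + C\norm{a}_{\mathcal{H}} \sum_{j \in B_J} \delta_j.
\end{equation*}
The contributions of different $J$ add in $\ell_2$, so their total is at most $C\norm{a}_{\mathcal{H}}$.

We have shown that
\begin{equation*}
\norm{ua} \leq C\norm{a}_{\mathcal{H}} + \nu_{\Sigma^0}(ua), \qquad a \in \ell_\infty^m.
\end{equation*}
The last term equals $\norm{u'a}$ for a contraction $u' \colon \ell_\infty^m \to \ell_2(\ell_1)$.
Consequently, $\pi_2(u) \leq C + K(\ell_2(\ell_1))$, and $K(E)$ is finite.

\emph{Step 4: Failure of (H2).}
Fix $J$ and let $E_J \subset E$ be the sum of the spaces $H_j$ with $j \in B_J$.
Let $t \in E_J \otimes E_J$ be the tensor with matrix $\bigoplus_{j \in B_J} U_j$.
The unit ball of $E_J^*$ is the convex hull of the Euclidean unit ball and of a set of vectors of the form
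\begin{equation} \label{special}
\psi = (\Xi_{j,\Sigma_j}c_j)_{j \in B_J}, \qquad \#\Sigma_j \leq k_j, \quad \abs{c_j} \leq 1.
\end{equation}
Such a vector satisfies $\abs{\psi} \leq 2\sqrt{J}$ by (b).
If $\psi$ and $\psi'$ are both of the form \eqref{special}, then (d) gives
\begin{equation*}
\sum_{j \in B_J} \abs{\langle U_j\psi_j,\psi'_j \rangle}
\leq \sum_{j \in B_J} \frac{\delta_j}{k_j} \norm{c_j}_{\ell_1}\norm{c'_j}_{\ell_1}
\leq \sum_{j \in B_J} \delta_j \leq 1.
\end{equation*}
When at least one of two functionals lies in the Euclidean unit ball, we use the Cauchy--Schwarz inequality instead.
It follows that $\norm{t}_\vee \leq 2\sqrt{J}$.

Now let $v$ be the map $x \mapsto (d_j^{-1/2}x_j)_{j \in B_J}$ from $E_J$ into the Hilbert sum of these spaces $H_j$.
Since $\norm{\varphi_\omega} \leq 1$, property (e) shows that every $A \colon \ell_2^n \to E_J$ satisfies
\begin{equation*}
\norm{vA}_{\HS}^2 = \sum_k \abs{Ae_k}_J^2
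\leq \frac{4}{N_J} \sum_{\omega \in \Omega_J} \sum_k \varphi_\omega(Ae_k)^2 \leq 4\norm{A}^2.
\end{equation*}
If $t = \sum_k Ae_k \otimes Be_k$, then $(vA)(vB)^* = \bigoplus_{j \in B_J} d_j^{-1}U_j$, and this matrix has trace norm $J$.
Hence $J \leq 4\norm{A}\norm{B}$.
We conclude that
\begin{equation*}
\gamma_2(t) \geq \frac{J}{4} \geq \frac{\sqrt{J}}{8}\norm{t}_\vee.
\end{equation*}
As $J$ is arbitrary, (H2) fails.
\end{proof}

\begin{Cor} \label{nocotype}
There are separable infinite-dimensional Banach spaces $X$ and $Y$ such that
$X \hat{\otimes} Y = X \check{\otimes} Y$ and $X$ does not have cotype~2.
Moreover, $X$ does not embed isomorphically into any Banach space $X_1$ with
$X_1 \hat{\otimes} X_1 = X_1 \check{\otimes} X_1$.
\end{Cor}

\begin{proof}
Apply Theorem~\ref{main} to the space $E$ of Theorem~\ref{example} and to $F = \{0\}$.
The resulting space $X$ contains $E$, so $(X,X)$ does not satisfy (H2).
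The two assertions follow from Theorem~\ref{pisier} and Corollary~\ref{single}~(ii), respectively.
\end{proof}

\begin{Rem}
We do not decide whether cotype~2 is forced in the special case $X=Y$.
By Corollary~\ref{single}~(ii), this is equivalent to asking whether Condition~(H) for $(E,E)$ implies that $E$ has cotype~2.
\end{Rem}

\appendix
\section{Supplements on Gaussian vectors}

We prove Lemma~\ref{frames} by a random choice.
For (c), we use a net in the space of operators, as in the work of Gluskin~\cite{Glu}.
The probabilistic inequalities below can be found in Ledoux and Talagrand~\cite{LT}.

\begin{proof}[Proof of Lemma~\ref{frames}]
Suppose that the choices have been made for $B_1,\dots,B_{J-1}$.
We keep $J$ fixed and let $b = b_J$ tend to infinity.
Property (a) holds for large $b$.
Put $\xi_{\omega,j} = d_j^{-1/2}g_{\omega,j}$, where the $g_{\omega,j}$ are independent standard Gaussian vectors in $H_j$.
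We show that each of (b)--(e) holds with probability tending to one.
For $j \in B_J$, write $k$, $d$, $\delta$, and $N$ for $k_j$, $d_j$, $\delta_j$, and $N_J$.
Note that $\delta$ is fixed, $k \geq b$, $d = k^3$, and $\log N = O(\log b)$.

Let $A$ be a contraction on $H_j$.
Call a nonempty set $\Sigma \subset \Omega_J$ with $\#\Sigma \leq k$ \emph{bad} for $A$ if
\begin{equation*}
\norm{A\Xi_{j,\Sigma}} > \tau(A) + 2\delta.
\end{equation*}
Chevet's inequality gives $\mathbb{E}\norm{A\Xi_{j,\Sigma}} \leq \tau(A) + \sqrt{k/d}$, which is at most $\tau(A) + \delta$ for large $b$.
The norm is a $d^{-1/2}$-Lipschitz function of the Gaussian coordinates.
By Gaussian concentration, a given set is therefore bad with probability at most $\exp(-\delta^2d/2)$.
There are at most $N^k$ sets to consider, and
\begin{equation*}
\beta = N^k\exp(-\delta^2d/2)
\end{equation*}
tends to zero.

(b)
With probability at least $1-\beta$, no set is bad for the identity.
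Since $1 + 2\delta \leq 2$, this gives (b).

(c)
Take a $\delta$-net, for the operator norm, in the set of contractions on $H_j$, with at most $(3/\delta)^{d^2}$ elements.
For a fixed operator, the events that pairwise disjoint sets are bad are independent.
Thus the probability that some member of the net has $d^2$ pairwise disjoint bad sets is at most $(3\beta/\delta)^{d^2}$, which tends to zero.
Assume that this does not occur and that (b) holds.

To check (c), we may replace $A$ by $(A^*A)^{1/2}$ and assume that $\norm{A}=1$.
Choose $A'$ in the net with $\norm{A-A'} \leq \delta$.
Let $W$ be the union of a maximal disjoint family of sets that are bad for $A'$.
Then $\#W \leq d^2k = k^7$.
A set $\Sigma$ that is disjoint from $W$ and has at most $k$ elements is not bad for $A'$, and so
\begin{equation*}
\norm{A\Xi_{j,\Sigma}} \leq \norm{A'\Xi_{j,\Sigma}} + 2\delta \leq \tau(A') + 4\delta \leq \tau(A) + 5\delta.
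\end{equation*}

(d)
Fix vectors satisfying (b), so that $\abs{\xi_{\omega,j}} \leq 2$.
If $U$ is a uniformly distributed orthogonal map, concentration on the sphere gives
\begin{equation*}
\mathbb{P}\bigl( \abs{\langle U\xi_{\omega,j},\xi_{\omega',j} \rangle} > \delta/k \bigr) \leq 2\exp(-\delta^2k/32).
\end{equation*}
For large $b$, the right-hand side is less than $N^{-2}$.
Hence a suitable $U_j$ exists.

(e)
Let $D = \sum_{j \in B_J} d_j$ and $g_\omega = (g_{\omega,j})_{j \in B_J} \in \mathbb{R}^D$.
With $y = (d_j^{-1/2}x_j)_{j \in B_J}$, we have $\varphi_\omega(x) = \langle g_\omega,y \rangle$ and $\abs{y} = \abs{x}_J$.
Symmetrization and the contraction principle yield
\begin{equation*}
\mathbb{E} \sup_{\abs{y}=1} \biggl\lvert \frac{1}{N} \sum_{\omega \in \Omega_J} \abs{\langle g_\omega,y \rangle} - \sqrt{2/\pi} \biggr\rvert \leq 4\sqrt{D/N}.
\end{equation*}
Since $D/N$ tends to zero and $\sqrt{2/\pi} > 1/2$, property (e) holds with probability tending to one.
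\end{proof}

\end{document}
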